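\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\vol}{vol}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Wa}{\widetilde{W}}
\title{\textbf{Crystallized Decomposition Numbers of DAHA at Roots of Unity
and of Rational DAHA in Large Characteristic}}
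\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $W$ be any irreducible Weyl group. We prove a Lusztig type character
formula for the simple graded modules of the rational DAHA of $W$ in
characteristic $p\gg0$. It holds for every equal parameter $c\in\F_p$ outside
a set whose size is bounded in terms of $W$. We also treat the DAHA itself when
$q$ is a root of unity and $t$ is a power of $q$. For its principal block we
determine the dimensions of the simple modules and the composition factors of
the polynomial representation. Both answers come from one Kazhdan--Lusztig type
algorithm, whose input is a two-variable Molien matrix of $W$. No symplectic
resolution is used. The positivity behind the algorithm comes from Frobenius
weights of local systems on the space whose fundamental group is the double
affine Artin group.
\end{abstract}

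\tableofcontents

\section{Introduction}
\paragraph{Double affine Hecke algebra}
Cherednik's double affine Hecke algebra (DAHA) of a root system depends on
parameters $q,t$ and acts on a ring of Laurent polynomials \cite{Ch}. If $q$ is
not a root of unity, the multiplicities in its category $\mc{O}$ have a
geometric description, due to Vasserot \cite{Va}. For $GL_n$, Kasatani
\cite{Kasa} conjectured an explicit composition series of the polynomial
representation. Enomoto \cite{En} proved the conjecture under mild
restrictions, which were removed in \cite{ES}. Enomoto passes from the DAHA to
the degenerate DAHA, then to the rational DAHA, and finally to the $v$-Schur
algebra. The decomposition numbers of the last algebra are the values at $1$ of
``crystallized'' decomposition numbers, which are computed from a bar involution
\cite{VV}.

\paragraph{Roots of unity and characteristic $p$}
This method stops when $q$ is a root of unity. The DAHA is then finite over its
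centre and all its simple modules are finite-dimensional. The same happens to
the rational DAHA in characteristic $p$. To find these simple modules is the
analogue of the problem addressed by Lusztig's conjectures on quantum groups
and modular Lie algebras. The expected answer is a canonical basis in the
equivariant $K$-theory of a symplectic resolution, as in \cite{BM,Hi}. But if
$V$ is the reflection representation of a Weyl group $W$, then $(V\oplus V^*)/W$
has such a resolution only in types $A$, $B$ and $C$ \cite{GK}.

\paragraph{Main results}
We give an answer which is uniform in the root system. Start from the matrix
\begin{equation}\label{molien}
M_{\mu\lambda}(v,z)=\frac1{|W|}\sum_{w\in W}\mu(w)\lambda(w)\,
\frac{\det_V(1-zv^{-1}w)}{\det_V(1-zvw)}\qquad(\lambda,\mu\in\Irr W).
\end{equation}
A ``slope'' $s\in(0,1)$ defines an order on the pairs $(\lambda,j)$,
$j\in\bb{Z}$. Two triangular factorizations with respect to this order turn $M$
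into a matrix $D^s(v,z)$; see \S\ref{alg}. Theorem \ref{main} says the
following.
\begin{itemize}
\item For $p\gg0$ and all but a bounded number of $c\in\F_p$, the graded
decomposition matrix of the rational DAHA with parameter $c$ is $D^{c/p}(1,z)$.
\item Let $q$ have order $N$, for example any large prime, and let $t=q^{-c}$.
Then $D^{c/N}(1,z)$ gives the dimensions of the simple modules in the principal
block of the DAHA. Its column indexed by $\triv$ gives the composition factors
of the polynomial representation in this block.
\end{itemize}

\paragraph{Relationships of these algebras}
As in \cite{En}, we compare the DAHA with its two degenerations. Here
information travels in both directions.
\[
\begin{array}{ccc}
\text{DAHA over }\bb{C} & \overset{(3)}{\rightsquigarrow} &
\text{DAHA over }\overline{\F}_p\\[2pt]
 & & \big\updownarrow\ {\scriptstyle(1)}\\[2pt]
\text{rational DAHA at }0 & \overset{(2)}{\longleftrightarrow} &
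\text{rational DAHA at }c
\end{array}
\]
\begin{quote}
(1) \textbf{Alcoves.} The principal blocks of the DAHA and of the degenerate
DAHA are described by one arrangement of hyperplanes in the fundamental alcove.
The second block is also a block of the rational DAHA.

(2) \textbf{Losev's wall-crossing \cite{Lo1}.} Reducing wall-crossing bimodules
modulo $p$, we connect $c$ to $0$ by derived equivalences. They give the
rational block a second grading and compute its bar involution. They do not
show that this grading is positive.

(3) \textbf{Weights \cite{De1,Laf}.} Modules over the complex DAHA are local
systems on an algebraic variety. Frobenius weights give the principal block a
positive grading, which survives reduction modulo $p$.

(4) \textbf{Comparison of gradings.} We determine all gradings of the block up
to conjugacy. It follows that the computable grading of (2) is positive.
\end{quote}

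\section{DAHA at Roots of Unity}
\setcounter{subsection}{-1}
\subsection{Notations}
Let $R$ be a reduced irreducible root system of rank $n$, with root lattice
$Q$, coroot lattice $Q^\vee$, Weyl group $W$ and degrees $d_1,\dots,d_n$. Over
any field, $V$ denotes the span of $Q^\vee$. The group $\Wa=Q^\vee\rtimes W$
permutes the affine roots $\alpha+m$ $(\alpha\in R,\ m\in\bb{Z})$. The
fundamental alcove $A$ is given by $a_0,\dots,a_n>0$, and $s_i$ is the
reflection in $a_i$.

We write $\F=\overline{\F}_p$. The prime $p$ is always larger than a constant
depending only on $W$; in particular $p>|W|$. The irreducible representations
of $W$ are defined over $\bb{Q}$, and we identify them with their reductions.
Let $\kappa_\lambda\in\bb{Z}_{\ge0}$ be the scalar by which
$\sum_{\alpha>0}(1-s_\alpha)$ acts on $\lambda\in\Irr W$.

\subsection{DAHA and degenerate DAHA}
Let $N$ be prime to $|W|$ and let $0<c<N$ be an integer. Let $K$ be $\bb{C}$ or
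$\F$. We consider an algebraic group $\bb{G}$ with an action of $\Wa$, and
functions $\varphi_a$ with $w(\varphi_a)=\varphi_{wa}$, in two cases.
\begin{itemize}
\item[(m)] $\bb{G}=\Hom(Q,K^\times)$, $q\in K^\times$ has order $N$,
$\xi\in Q^\vee$ translates by $q^\xi$, and $\varphi_{\alpha+m}=1-q^mX^\alpha$.
\item[(a)] $K=\F$, $N=p$, $\bb{G}=V$, $\xi\in Q^\vee$ translates by $\xi$, and
$\varphi_a=a$.
\end{itemize}
\begin{dfn}
Consider the subalgebra of $K(\bb{G})\rtimes\Wa$ generated by $K[\bb{G}]$ and
\[
\theta_i=\frac{\varphi_{a_i-c}}{\varphi_{a_i}}\,(1-s_i)\qquad(0\le i\le n).
\]
In case (m) it is the DAHA $\mc{H}_{N,c}(K)$, with $t=q^{-c}$ and
$T_i=t-\theta_i$. In case (a) it is the degenerate DAHA $\bb{H}^{deg}_c$.
\end{dfn}

We use the following standard facts \cite{Ch,Ion}. The DAHA has a PBW basis
over $\bb{Z}[q]$. It is finite over the central subalgebra generated by the
$W$-invariants in the $N$-th powers of the $X$'s and in the $N$-th powers of
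the $Y$'s. In case (a) the $1-\theta_i$ generate a copy of $\Wa$, and
$\bb{H}^{deg}_c=\F\Wa\otimes\F[V]$. This algebra is also finite over its centre.
It is the algebra of differential-reflection operators on the torus
$T=\Spec\F[Q^\vee]$ generated by $\F[T]$, $W$ and the Dunkl--Cherednik
operators. The latter generate $\F[V]$, and they act on $\F[T]$ triangularly
with weights in $Q^\vee\otimes\F_p$.

\begin{thm}[van der Lek \cite{Lek}; see \cite{Ion,IS}]\label{lek}
There is a smooth variety $\mc{U}$ over a number field such that
$\mc{H}_{N,c}(\bb{C})$ is the quotient of $\bb{C}[\pi_1(\mc{U}(\bb{C}))]$ by
finitely many relations $f_i(g_i)=0$. Each $g_i$ is a small loop around a
boundary divisor of a smooth compactification. The roots of $f_i$ are distinct
roots of unity.
\end{thm}
The cited papers identify the double affine Artin group with the fundamental
group of a regular orbit space. That space is a fibre bundle over the upper
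half plane, and we take for $\mc{U}$ the fibre over a CM point. It is the
quotient by $W$ of the complement of the mirrors in a $\bb{C}^\times$-bundle
over an abelian variety. The relations say that the loop in $\bb{C}^\times$
acts by $q$, and that loops around mirrors have eigenvalues $t^{1/2}$ and
$-t^{-1/2}$. These are distinct because $N$ is odd.

\subsection{Polynomial representation and principal block}
In both cases the algebra acts on $K[\bb{G}]$. This is the polynomial
representation, and its endomorphism ring is $K[\bb{G}]^{\Wa}$. Let
$\Omega\cong Q^\vee/NQ^\vee$ be the orbit of the identity $0\in\bb{G}$, and let
$\mf{n}\subset K[\bb{G}]^{\Wa}$ be its maximal ideal. Put
\[
\mathsf{P}=K[\bb{G}]/\mf{n}K[\bb{G}],\qquad\dim\mathsf{P}=N^n|W|.
\]
\begin{dfn}
The principal block is the category of finite-dimensional modules which have the
generalized central character of $\mathsf{P}$.
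\end{dfn}
The simple subquotients of $K[\bb{G}]$ in this block are the composition factors
of $\mathsf{P}$. Since our algebras are finite over their centres, central
characters correspond to the indecomposable summands of the category of
finite-dimensional modules.

\section{Rational DAHA in Characteristic $p$}
\subsection{Rational degeneration}
\begin{dfn}
The rational DAHA $\bb{H}_c$ is generated by $W$, commuting elements $x\in V^*$
and commuting elements $y\in V$. The group $W$ acts on $x$ and $y$ by
conjugation, and
\[
[y,x]=\langle x,y\rangle-c\sum_{\alpha>0}\langle\alpha,y\rangle
\langle x,\alpha^\vee\rangle s_\alpha .
\]
\end{dfn}
The Euler grading is given by $\deg x=1$, $\deg y=-1$. It is induced by
$h=\sum x_iy_i+c\sum_{\alpha>0}(1-s_\alpha)$. An invariant form on $V$ gives the
Fourier automorphism $x\mapsto y$, $y\mapsto-x$, and an anti-involution
$x\leftrightarrow y$, $w\mapsto w^{-1}$.

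Now let the field be $\F$ and let $0\le c<p$ be an integer. By the PBW theorem
$\bb{H}_c$ is free of finite rank over the central subalgebra
$Z_0=\F[x^p]^W\otimes\F[y^p]^W$. Inverting the discriminant in $x$ gives the
Azumaya algebra $\mc{D}(V^{reg})\rtimes W$, and likewise for $y$. So $\bb{H}_c$
is reflexive over its centre and is Azumaya outside codimension two. Let
$\widehat{\bb{H}}_c$ be its completion at the origin of $\Spec Z_0$.

\subsection{Standard modules}
Let $\sharp$ be the involution of $\Irr W$ which exchanges the two members of
each pair of exceptional characters. These have degree $512$ in $E_7$ and
$4096$ in $E_8$; in all other types $\sharp$ is trivial. It preserves dimensions
and $\kappa$. \emph{When the integer $c$ is odd, the label $\lambda$ on a module
over $\bb{H}_c$ refers to the representation $\lambda^\sharp$.}

\begin{dfn}
For $\lambda\in\Irr W$ and $j\in\bb{Z}$, the standard module
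$\Delta_c(\lambda,j)=\F[x]\otimes\lambda$ is induced from $\lambda$ with $y=0$.
Its lowest degree is
\[
d_c(\lambda,j)=c\kappa_\lambda+pj .
\]
Its simple graded quotient is $L_c(\lambda,j)$. Its graded dual, twisted by the
anti-involution, is $\Delta_c(\lambda,j)^\vee$. We omit $j$ when $j=0$.
\end{dfn}
The $L_c(\lambda)$ are finite-dimensional, and they are all the simple
$\widehat{\bb{H}}_c$-modules. Let $B_c$ be the basic algebra of
$\widehat{\bb{H}}_c$ defined by their graded projective covers, with idempotents
$e_\lambda$. On a graded module $h-\deg$ commutes with the action. Hence all
degrees in $B_c$ are multiples of $p$, and we divide them by $p$. We use the
same names for graded modules, their completions, and the corresponding
$B_c$-modules.

\begin{lem}\label{std} \quad\\
(1) $\Delta_c(\lambda)$ is the largest graded quotient of $B_ce_\lambda$ with no
factor $L_c(\mu,j)$ such that $d_c(\mu,j)<d_c(\lambda,0)$.\\
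(2) $\Delta_c(\mu,j)$ has a finite projective resolution, and
$\Ext^\bullet(\Delta_c(\mu,j),Y)$ is computed by the complex with terms
$\Hom_W(\mu\otimes\Lambda^rV,\,Y_{d_c(\mu,j)-r})$.\\
(3) $\Ext^r(\Delta_c(\mu,j),\Delta_c(\lambda)^\vee)$ is $\F$ if
$(r,\mu,j)=(0,\lambda,0)$, and is zero otherwise.\\
(4) Put $S=\F[x^p,y^p]$. Then $B_0$ is graded Morita equivalent to
$\widehat S\rtimes W$, and $\Delta_0(\lambda)$ corresponds to
$\F[[x^p]]\otimes\lambda$.
\end{lem}
\begin{proof}
The quotient in (1) has no vectors of degree less than $d_c(\lambda,0)$, so $y$
kills its generators. Part (2) comes from the Koszul resolution in $y$. Part (3)
follows because $\Delta_c(\lambda)^\vee$ is cofree over $\F[y]$. For (4), the
completed Weyl algebra is a matrix algebra over $\widehat S$. Its splitting
module is equivariant for the linearly reductive group $W\times\bb{G}_m$, with
fibre $L_0(\triv)$.
\end{proof}

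\section{Relationships between the Blocks}
\subsection{DAHA and degenerate DAHA}
For $s\in(0,1)$, the hyperplanes $\alpha\in s+\bb{Z}$ $(\alpha\in R)$ cut $A$
into regions. Label a region by the integers $\lfloor\alpha-s\rfloor$. Consider
the set of labels, the pairs of regions with a common facet, and the regions
with a facet on a given wall of $A$. These data are decided by finitely many
linear inequalities. So there is a finite set $\Sigma\subset[0,1]\cap\bb{Q}$
such that they are constant on each component $I$ of $[0,1]\setminus\Sigma$. We
include in $\Sigma$ the numbers $0,\frac12,1$ and all fractions in $[0,1]$ with
a denominator $\kappa_\lambda-\kappa_\mu\ne0$. Let $\vol_s(\rho)$ be the volume
of a region $\rho$, where $A$ has volume $1$.

Put $O=K[[V]]$, with $\Wa$ acting through $W$. Let $\mc{C}_I(K)$ be the linear
category whose objects are the regions and whose morphisms are the elements of
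$\Frac(O)\rtimes\Wa$ generated by the following:
\begin{itemize}
\item the elements of $O$, at every region;
\item $\alpha:\rho\to\rho'$ and $1:\rho'\to\rho$, when $\rho,\rho'$ share a
facet on $\alpha\in s+\bb{Z}$ and $\alpha$ is larger on $\rho$;
\item $\alpha_i^{-1}(1-s_i):\rho\to\rho$, when $\rho$ has a facet on $a_i=0$,
where $\alpha_i$ is the linear part of $a_i$.
\end{itemize}
It has a module $\mathsf{P}_I$ with value $O/(O^W_+)$ at every region.

\begin{prop}\label{alc}
Let $c/N\in I$. In both cases (m) and (a), the category of finite-dimensional
modules on which $\mf{n}$ is nilpotent is equivalent to that of
finite-dimensional $\mc{C}_I(K)$-modules. The module $\mathsf{P}$ corresponds to
$\mathsf{P}_I$, and
\begin{equation}\label{vol}
\dim Y=N^n\sum_\rho\vol_{c/N}(\rho)\dim Y(\rho).
\end{equation}
\end{prop}
\begin{proof}
Extend scalars from the central subalgebra $K[\bb{G}]^{\Wa}$ to its completion
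at $\mf{n}$. Then $K[\bb{G}]$ becomes a product of complete local rings
$O_\omega$, with idempotents $1_\omega$ $(\omega\in\Omega)$. Identify $O_0$ with
$O$ equivariantly for $W$. In this ring $\varphi_{\alpha+m}$ is a unit if
$N\nmid m$, and a unit times $\alpha$ otherwise.

The stabilizer of $0$ is $NQ^\vee\rtimes W$, the affine Weyl group of the alcove
$NA$. So each $\omega$ is $w(0)$ for a unique $w\in\Wa$ with
$w^{-1}A\subset NA$. Replace each element $1_{\omega'}u1_\omega$ by
$w'^{-1}1_{\omega'}u1_\omega w$. The algebra becomes a category whose objects are
the alcoves in $NA$, with morphisms in $\Frac(O)\rtimes(NQ^\vee\rtimes W)$. It is
generated by $O$ and the components of the $\theta_i1_\omega$.

The affine root $b=w^{-1}a_i=\alpha+m$ is positive on $w^{-1}A$ and vanishes on
one of its walls. If $N\mid m$, this is a wall of $NA$, and $\theta_i1_\omega$
becomes a unit times $\alpha^{-1}(1-s_b)$. Otherwise $\theta_i1_\omega$ has two
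components. One lies in $O$. The other goes to the alcove across $b=0$ and equals
$-\varphi_{-b-c}/\varphi_{-b}$. This is a unit times $\alpha$ if the wall lies in
$\alpha\in c+N\bb{Z}$, and a unit otherwise.

Now rescale by $1/N$. The $N^n\vol_{c/N}(\rho)$ alcoves in a region $\rho$ are
identified with each other by the morphism $1$. The remaining generators are
those of $\mc{C}_I(K)$. Finally $w^{-1}1_\omega\mathsf{P}=O/(O^W_+)$.
\end{proof}

\subsection{Changing the parameter of the rational DAHA}
We first work over $\bb{C}$. Write $\bb{H}_\gamma$ for the rational DAHA with
parameter $\gamma$. Write $\Delta_\gamma(\lambda)$ and $\nabla_\gamma(\lambda)$
for the standard and costandard objects of its category $\mc{O}_\gamma$. Both
are finitely generated over $\bb{C}[x]$. Let $e$ and $e_-$ be the trivial and
sign idempotents of $W$. We need two known results.
\begin{itemize}
\item[(S)] \cite{BEG,BC,Op}. There is an isomorphism
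$e\bb{H}_\gamma e\cong e_-\bb{H}_{\gamma+1}e_-$. Suppose that the Hecke algebra
with parameter $e^{2\pi i\gamma}$ is semisimple, for example that
$\gamma\in\bb{Z}$ or $\gamma\notin\bb{Q}$. Then $\bb{H}_\gamma$ and
$\bb{H}_{\gamma+1}$ are simple, and the resulting Morita equivalence sends
$\Delta_\gamma(\lambda)$ to $\Delta_{\gamma+1}(\lambda^\sharp)$. If there are two
root lengths, either of the two parameters can be shifted alone in the same way.
A sufficiently divisible shift preserves the labels.
\item[(L)] \cite[Theorem 4.1]{Lo1}. Let $\gamma_+,\gamma_-$ be spherical, that is,
$\bb{H}e\bb{H}=\bb{H}$ for both. Let their difference be integral and sufficiently
divisible. Suppose that they lie in opposite open chambers for the hyperplanes
on which the lowest $h$-weights of two standard modules coincide. Then there is
a Harish-Chandra bimodule $\mc{B}$ such that $\mc{B}\otimes^L-$ is an equivalence
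$D^b(\mc{O}_{\gamma_+})\to D^b(\mc{O}_{\gamma_-})$ sending
$\Delta_{\gamma_+}(\lambda)$ to $\nabla_{\gamma_-}(\lambda)$.
\end{itemize}
These bimodules are $\bb{Z}$-graded by $b\mapsto hb-bh$.

\begin{lem}
The functor in (L) is an equivalence between the bounded derived categories of
all finitely generated modules.
\end{lem}
\begin{proof}
The algebras have finite global dimension. The right adjoint is the tensor
product with the derived dual of $\mc{B}$, whose cohomology consists of
Harish-Chandra bimodules \cite[\S3]{Lo1}. So it preserves the full subcategory
$D^b(\mc{O})$ (for fullness see \cite{Et2}), and it is the inverse functor there.
Thus the cones of the unit and counit are complexes of bimodules which kill
$\mc{O}$.

Suppose that one cone is nonzero. Its top cohomology has a simple Harish-Chandra
quotient $\mc{B}'$, and $\mc{B}'\otimes L=0$ for all $L\in\mc{O}$. The right
annihilator $J$ of $\mc{B}'$ is primitive, and $\mc{B}'$ is torsion-free over
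$\bb{H}/J$. So there is a nonzero map of right modules $\mc{B}'\to\bb{H}/J$. But
$J$ is the annihilator of some $L\in\mc{O}$ by \cite{Gi}. Then
$\mc{B}'\otimes L\to L$ is nonzero, a contradiction.
\end{proof}

We now choose a finite amount of data. By (S) over $\bb{Q}(\gamma)$, there is a
nonzero $f\in\bb{Z}[\gamma]$ such that the equivalence in (S), together with its
effect on standard modules, is defined over $\bb{Z}[\gamma,1/f]$. At an integral
or irrational root of $f$ we use (S) directly.

In every other class modulo $\bb{Z}$ which contains a root of $f$, choose
$\gamma_-\ll0\ll\gamma_+$ beyond all the roots, with even and sufficiently
divisible difference. We obtain a derived equivalence sending
$\Delta_{\gamma_+}(\lambda)$ to $\nabla_{\gamma_-}(\lambda)$. For one root length
this is (L). For two root lengths, fix a sufficiently divisible $m>0$ and apply
(L) to the pairs $(\gamma_\pm\pm m,\gamma_\pm)$, which lie in opposite open
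chambers. This suffices by (S): for all but finitely many $\gamma$, the pair
$(\gamma\pm m,\gamma)$ is spherical and is linked to $(\gamma,\gamma)$ by a Morita
equivalence preserving standard, and hence costandard, modules.

\begin{dfn}
Let $\mc{E}\subset\bb{Q}\setminus\bb{Z}$ be the finite set of numbers
$\gamma_-+1,\dots,\gamma_+-1$, taken over all the chosen pairs. It depends only
on $W$. An integer $0\le c<p$ is \emph{admissible} if it is not congruent modulo
$p$ to an element of $\mc{E}$. In particular $0$ is admissible.
\end{dfn}

\begin{prop}\label{wall}
Let $c<c'$ be consecutive admissible integers. There is a graded tilting complex
over $B_c$ with endomorphism algebra $B_{c'}$. Under the derived equivalence,
$\Delta_{c'}(\lambda)$ corresponds to a module $Y_\lambda$ which is finitely
generated over the $x$'s. The space $\Tor^{\F[x]}_\bullet(Y_\lambda,\F)$ consists
of $\lambda$ in $\Tor_0$ in degree $d_c(\lambda,0)$, and of finitely many $\mu$
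in degrees $d_c(\mu,j)$ such that
\[
j>0,\qquad d_{c'}(\mu,j)<d_{c'}(\lambda,0).
\]
\end{prop}
\begin{proof}
The chosen bimodules and isomorphisms, and the relevant $\Tor$ and $\Ext$ groups,
involve modules with good filtrations over algebras whose associated graded
algebras are finite over their centres. By generic freeness they survive
reduction modulo almost all primes. For large $p$ the strings
$\gamma_-,\dots,\gamma_+$ stay disjoint from each other, from $0$, and from the
other roots of $f$. So there are two cases.

In the first case $c'=c+1$, and (S) gives $Y_\lambda=\Delta_c(\lambda)$. In the
second, $(c,c')\equiv(\gamma_-,\gamma_+)$ and $c'-c=\gamma_+-\gamma_-$, and
$Y_\lambda$ is the reduction of $\nabla_{\gamma_-}(\lambda)$. In both cases the
functor preserves $h$-weights in characteristic $0$. So it lowers the lowest
degree by $(c'-c)\kappa_\lambda$, and $Y_\lambda$ begins in degree
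$d_c(\lambda,0)$.

The $\mu$-part of $\Tor^{\bb{C}[x]}_\bullet(\nabla_{\gamma_-}(\lambda),\bb{C})$ is
dual to $\Ext^\bullet(\nabla_{\gamma_-}(\lambda),\nabla_{\gamma_-}(\mu))$ and has
$h$-weight $\gamma_-\kappa_\mu$. Apart from the lowest weight space we thus have
\[
d_c(\mu,j)-d_c(\lambda,0)=\gamma_-(\kappa_\mu-\kappa_\lambda)>0 .
\]
Hence $\kappa_\mu<\kappa_\lambda$, $j>0$, and
$d_{c'}(\mu,j)-d_{c'}(\lambda,0)=\gamma_+(\kappa_\mu-\kappa_\lambda)<0$.

Finally, a graded tilting complex identifies the centres of $\bb{H}_c$ and
$\bb{H}_{c'}$ as graded algebras. The points over the origin of $\Spec Z_0$ are
exactly the $\bb{G}_m$-fixed points. So the equivalence passes to the completions
by flat base change.
\end{proof}

\begin{cor}\label{centre}
For admissible $c$ the centre of $B_c$ is $\widehat S^W$. In particular the
finite-dimensional $B_c$-modules form a single block.
\end{cor}
\begin{proof}
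The centre is a derived invariant. Use Lemma \ref{std}(4).
\end{proof}

\subsection{Degenerate DAHA and rational DAHA}
Put $\overline\Delta_c=\Delta_c(\triv)/(\F[x^p]^W_+)$.
\begin{prop}\label{degrat}
Let $c\neq0$ be admissible. The principal block of $\bb{H}^{deg}_c$ is equivalent
to the category of finite-dimensional $\widehat{\bb{H}}_c$-modules. The
equivalence preserves dimensions and sends $\mathsf{P}$ to $\overline\Delta_c$.
\end{prop}
\begin{proof}
Choose a $W$-equivariant isomorphism between the formal neighbourhoods of
$1\in T$ and $0\in V$. As in \cite{Et1}, both algebras are generated there by
the functions, by $W$, and by the operators
\[
\xi-c\sum_{\alpha>0}\frac{\xi(u_\alpha)}{u_\alpha}(1-s_\alpha).
\]
Here $\xi$ is a vector field and $u_\alpha$ is any equation of the mirror of
$s_\alpha$; another choice changes the operator by a combination of functions
and elements of $W$. So the finite-dimensional $\bb{H}^{deg}_c$-modules with
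$Q^\vee$ unipotent are the same as the finite-dimensional $\bb{H}_c$-modules with
$x$ nilpotent. The $\widehat{\bb{H}}_c$-modules form one block of this category.
That block contains a quotient of $\F[T]$, so $\mf{n}$ is nilpotent on it.

Induce the trivial module of $W$ at the base point. On one side we get the
polynomial representation $\F[V]$, and on the other we get $\F[y]$. The module
$\F[y]/(\F[y^p]^W_+)$ lies in our block and is the quotient of $\F[V]$ by an
ideal of its endomorphism ring. So it maps onto $\mathsf{P}$, and the two are
equal because both have dimension $p^n|W|$. Now twist by the Fourier
automorphism.
\end{proof}

\begin{cor}\label{sum}
Let $c$ be admissible, let $p\nmid N$, and let $c/p$ and $c_0/N$ lie in the same
interval $I$. Then the principal block of $\mc{H}_{N,c_0}(\F)$ is equivalent to
the category of finite-dimensional $B_c$-modules, and $\mathsf{P}$ corresponds
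to $\overline\Delta_c$.
\end{cor}

\section{Gradings and Crystallized Decomposition Numbers}
\subsection{The algorithm}\label{alg}
We use matrices indexed by $\Irr W$. Their entries are Laurent series in $z$,
whose coefficients are finite integral sums of rational powers of $v$. A bar
replaces $v$ by $v^{-1}$. A star transposes the matrix and inverts both $v$ and
$z$. Let $E_{\mu\lambda}$ be the matrix units.

Fix $s\in(0,1)\setminus\Sigma$. A term $z^jE_{\mu\lambda}$ is \emph{positive} or
\emph{negative} according to the sign of its height
\[
j+s(\kappa_\mu-\kappa_\lambda).
\]
A matrix is \emph{unipotent} if it is $1$ plus positive terms. Such matrices form
a group.

\begin{lem}\label{gauss}
There is a unique matrix $U$, equal to $1$ plus negative terms with $j>0$, such
that $MU$ is unipotent. It has finitely many terms.
\end{lem}
\begin{proof}
We have $M\equiv1$ modulo $z$, and no term with $j>0$ has height zero. The
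coefficient of $z^j$ in $MU$ is $U_j$ plus an expression in the $U_i$ with $i<j$.
So $U_j$ must be minus the negative part of that expression. There are only
finitely many negative terms with $j>0$.
\end{proof}

Put $G^s=U^*MU$. For $\nu:\Irr W\to\bb{Q}$, let $v^\nu$ be the corresponding
diagonal matrix.

\begin{lem}\label{uniq}
There is at most one unipotent matrix $D$ such that $D-1$ contains only positive
powers of $v$ and, for some $\nu$,
\begin{equation}\label{KL}
v^{-\nu}G^sv^{\nu}=\overline D^{\,-1}D .
\end{equation}
\end{lem}
\begin{proof}
The bar of the right side is its inverse. Hence
$\overline{G^s}^{\,-1}=v^{-2\nu}G^sv^{2\nu}$. This determines
$\nu(\lambda)-\nu(\mu)$ whenever $G^s_{\mu\lambda}\ne0$, so it determines the left
side of \eqref{KL}. The equation then gives each coefficient of $D-\overline D$
in terms of coefficients of $D$ of smaller height. The condition on the powers of
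$v$ recovers the coefficient of $D$.
\end{proof}

\begin{dfn}
We write $D^s(v,z)$ for this matrix and call its coefficients the crystallized
decomposition numbers of slope $s$.
\end{dfn}
The two proofs compute $D^s$ from \eqref{molien}, and the result depends only on
the interval $I$ containing $s$. Existence is part of the Main Theorem.

\subsection{The second grading}
A grading of a complete algebra or module means a compatible family of gradings
on its quotients by powers of the radical. We allow degrees in
$\frac1m\bb{Z}$. The automorphism groups below are inverse limits of linear
algebraic groups along surjections whose kernels are eventually unipotent. So
their maximal tori are finite-dimensional and conjugate, and gradings are
rational cocharacters.

The next lemma is a form of the known gradability of rigid objects; compare
\cite{Ka,BM}.
\begin{lem}\label{rigid}
Suppose that $B_c$ has a second grading which commutes with the Euler grading.
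Then every Euler-graded tilting complex $X$ over $B_c$ admits a compatible second
grading.
\end{lem}
\begin{proof}
Choose second gradings on the projective terms of $X$. Then $\bb{G}_m$ moves the
differential $\partial$ in a family. Since $\Hom(X,X[1])=0$, this family is
trivial over every infinitesimal neighbourhood of $1\in\bb{G}_m$.

Work modulo a power of the radical, and let $\Gamma$ be the group of
Euler-graded automorphisms of the terms. The orbit $\Gamma\partial$ is locally
closed, so it contains $g\partial$ for $g$ in a dense open subset of $\bb{G}_m$.
Hence the stabilizer of $\partial$ in $\Gamma\rtimes\bb{G}_m$ maps onto
$\bb{G}_m$. The same holds for the inverse limit of the stabilizers, and so for a
maximal torus of it. A rational cocharacter of this torus which lifts the
identity of $\bb{G}_m$ is the required grading.
\end{proof}

For a bigraded module $Y$, let $Y\langle j,m\rangle$ be the shift by $j$ in the
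Euler degree and by $m$ in the second degree. Put
\[
\langle Y,Y'\rangle=\sum_{r,j,m}(-1)^rz^jv^m\dim\Ext^r(Y\langle j,m\rangle,Y').
\]
By Lemma \ref{std}(1), $\Delta_c(\lambda)$ inherits a second grading from
$B_ce_\lambda$. We bigrade $S$ by $\deg x^p=(1,1)$ and $\deg y^p=(-1,1)$.

\begin{prop}\label{gram}
Let $c\ne0$ be admissible. Then $B_c$ has a second grading, commuting with the
Euler grading and with the $e_\lambda$ in degree $0$, such that its centre is
$\widehat S^W$ with the above bigrading and
\[
\langle\Delta_c(\mu),\Delta_c(\lambda)\rangle=G^{c/p}_{\mu\lambda}.
\]
\end{prop}
\begin{proof}
Write $G_c$ for the matrix on the left. For $c=0$ use the bigrading of
$S\rtimes W$. The Koszul resolution in $y^p$ gives $G_0=M$.

Let $c<c'$ be consecutive admissible integers. Apply Lemma \ref{rigid} to each
indecomposable summand of the tilting complex of Proposition \ref{wall}. This
bigrades $B_{c'}$, the derived equivalence, the isomorphism of centres and the
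modules $Y_\lambda$.

We claim that $Y_\lambda$ is an iterated cone of shifts of standard modules, with
one copy of $\Delta_c(\mu,j)$ for each copy of $\mu$ in
$\Tor^{\F[x]}_\bullet(Y_\lambda,\F)$ in degree $d_c(\mu,j)$. Indeed, let $d$ be
the lowest degree in the cohomology of a complex $Y$. For $d_c(\mu,j)=d$, Lemma
\ref{std}(2) gives $\Ext^r(\Delta_c(\mu,j),Y)=\Hom_W(\mu,H^r(Y)_d)$. Take bases of
these spaces which are homogeneous for the second grading, and form the cone of
the evaluation map. This removes the part of $\Tor$ of degree $d$ and leaves the
rest unchanged. The process ends because $\Tor$ is finite-dimensional.

Therefore $[Y_\lambda]=\sum_\mu U'_{\mu\lambda}[\Delta_c(\mu)]$ and
$G_{c'}=U'^*G_cU'$. After shifting the summands of the tilting complex, $U'$ is
$1$ plus terms with $j>0$ which are negative for the slope $c'/p$. Such terms
stay negative for all larger slopes, and they are closed under products.

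By induction $G_c=U^*MU$, where $U$ is $1$ plus terms with $j>0$ which are
negative for the slope $c/p$. Then $U^*$ is unipotent. So is $G_c$, by Lemma
\ref{std}(2). Hence $MU$ is unipotent, and $U$ is the matrix of Lemma
\ref{gauss}.
\end{proof}

\subsection{The weight grading}
Call a grading \emph{positive} if the radical is the part of positive degree and
there is nothing in negative degree.

\begin{thm}\label{wt}
For large $p$ and every admissible $c\ne0$, the algebra $B_c$ has a positive
grading.
\end{thm}
\begin{proof}
There are finitely many intervals $I$, so we may fix one. Choose $c_0/N\in I$ and
put $\mc{H}=\mc{H}_{N,c_0}(\bb{C})$. Let $Z$ be its centre and $\mf{m}\subset Z$
the maximal ideal of the principal block. The formation of $Z$ and of its module
of derivations commutes with reduction modulo almost all primes.

\emph{Step 1. A finiteness property.} Let $\mf{d}\subset Z$ be the ideal generated
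by the values of all derivations. By Corollaries \ref{centre} and \ref{sum}, for
large $p$ the completion at $\mf{m}$ of the reduction of $Z$ is $\widehat S^W$.
The extension $\widehat S^W\subset\widehat S$ is \'etale in codimension one. So a
derivation of $\widehat S^W$ lifts to an invariant vector field, which vanishes at
the origin. On the other hand, the values of the Euler vector field generate the
maximal ideal, because $p>|W|$.

Hence $\mf{d}Z_{\mf{m}}=\mf{m}Z_{\mf{m}}$ modulo almost all primes, and therefore
over $\bb{C}$. This condition on a maximal ideal depends only on the completed
local ring, which is the centre of the block. Only finitely many maximal ideals
satisfy it, since they are isolated points of $\Spec Z/\mf{d}$.

\emph{Step 2. The Galois action.} Let $\pi$ be the fundamental group in Theorem
\ref{lek}. Take a large prime $\ell$ and identify $\bb{C}$ with
$\overline{\bb{Q}}_\ell$. The integral form of $\mc{H}$ is finite over its centre.
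So the finite-dimensional modules with a $\pi$-stable lattice are those with
integral central characters. They form a union of blocks which includes the
principal one. They are the continuous representations of the profinite
completion $\widehat\pi$ in which $f_i(g_i)=0$.

Choose $m$ such that $g_i^m=1$ in $\mc{H}$ for all $i$. Choose a number field $E$
containing the $m$-th roots of unity, over which $\mc{U}$, the base point and the
boundary divisors are defined. An element $\sigma$ of its Galois group acts on
$\widehat\pi$. It sends $g_i$ to a conjugate of $g_i^{\chi(\sigma)}$, where
$\chi$ is the cyclotomic character, and $\chi(\sigma)\equiv1$ modulo $m$. So it
preserves the relations and permutes the integral blocks. By Step 1, after
enlarging $E$ it fixes the principal block and each simple module in it.

\emph{Step 3. Weights.} On every module in the block, $\widehat\pi$ acts through
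an extension of a quotient of a fixed finite group by a pro-$\ell$ group. Choose
a place of $E$ with large residue characteristic $r$. All these modules factor
through the maximal prime-to-$r$ quotient of $\widehat\pi$. By the specialization
theorem \cite[XIII]{SGA} they are lisse sheaves on
$\mc{U}_{\overline{\F}_r}$, compatibly with Frobenius.

Each simple module $L$ is fixed by Frobenius, so it comes from a geometrically
irreducible Weil sheaf. After a twist this sheaf has determinant of finite order
\cite[1.3.4]{De1}. It is then pure of weight $0$ (\cite[VII.7]{Laf},
\cite[1.6]{De2}). By \cite[3.3.5]{De1},
\[
\Ext^1_{\mc{H}}(L,L')\subset H^1(\mc{U}_{\overline{\F}_r},L^*\otimes L')
\]
has weights $\ge1$.

The completion $\widehat{\mc{H}}$ at $\mf{m}$ is the inverse limit of the images
of the group algebra in the modules of the block. So Frobenius acts on it by an
automorphism. Let $J$ be its radical. Then
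$\widehat{\mc{H}}/J=\prod L\otimes L^*$ has weight $0$, and
\[
J/J^2=\bigoplus L'\otimes\Ext^1_{\mc{H}}(L,L')^*\otimes L^*
\]
has weights $\le-1$. Grade each $\widehat{\mc{H}}/J^i$ by minus the weight of the
generalized Frobenius eigenvalues. This is a positive grading of
$\widehat{\mc{H}}$.

\emph{Step 4. Reduction modulo $p$.} Let $\mc{A}$ be the direct sum of the graded
pieces of $\widehat{\mc{H}}$. Its centre $Z'$ is finitely generated, and $\mc{A}$
is finite over $Z'$. The pairs $(Z,\mc{H})$ and $(Z',\mc{A})$ have isomorphic
completions. By Artin approximation \cite{Ar}, they become isomorphic on a common
\'etale neighbourhood of $\mf{m}$ and of the vertex of $\Spec Z'$.

These data, together with a splitting of $\mc{A}_0$ into matrix algebras, are
defined over a finitely generated subring of $\bb{C}$. Such a ring maps to $\F$
for all large $p$. Hence the completion of $\mc{H}_{N,c_0}(\F)$ at its principal
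block has a positive grading. By Corollary \ref{sum}, its basic algebra is $B_c$
for every admissible $c$ with $c/p\in I$.
\end{proof}

\section{Main Theorem}
\subsection{Main Theorem}
\begin{thm}\label{main}
Let $W$ be an irreducible Weyl group. For every $s\in(0,1)\setminus\Sigma$ the
matrix $D^s(v,z)$ exists and has non-negative coefficients.\\
(1) There is a constant $p_0(W)$ such that, for $p>p_0(W)$ and every admissible
$0<c<p$,
\[
\sum_j\,[\Delta_c(\lambda):L_c(\mu,j)]\,z^j=D^{c/p}_{\mu\lambda}(1,z).
\]
(2) Let $N$ be prime to $|W|$, let $0<c<N$, and suppose that $s=c/N\notin\Sigma$.
The simple modules in the principal block of $\mc{H}_{N,c}(\bb{C})$ can be
labelled $\mc{L}_\lambda$ $(\lambda\in\Irr W)$ so that
\begin{align*}
[\mathsf{P}:\mc{L}_\lambda]&=\lim_{z\to1}\
D^s_{\lambda,\triv}(1,z)\prod_{i=1}^n(1-z^{d_i}),\\
\dim\mc{L}_\lambda&=\frac{(-1)^n}{n!}\sum_{\mu,j}
m_{\mu\lambda,j}\,\mu(1)\,(c\kappa_\mu+Nj)^n .
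\end{align*}
Here $\sum_jm_{\mu\lambda,j}z^j$ is the $(\mu,\lambda)$ entry of $D^s(1,z)^{-1}$,
which is a Laurent polynomial.
\end{thm}
If $N$ is a large prime, the hypothesis of (2) holds for all $0<c<N$.

\begin{exa}
Let $W=\mf{S}_3$, so that $\kappa=0,3,6$ on $\triv,V,\sgn$. Put $u=v-v^{-1}$. For
$s<\frac13$ we have $U=1$. For $\frac13<s<\frac12$,
\[
U=1-uz(E_{\triv,V}+E_{V,\sgn})+(v^2-1)z^2E_{\triv,\sgn}.
\]
For $\frac12<s<\frac23$ one adds $-uz^3E_{\triv,\sgn}$ to this. In each case
$\nu=0$, and we obtain the following table.
\[
\begin{array}{c|c|c}
s=c/p&\text{column $\triv$ of }(D^s)^{-1}&\dim L_c(\triv)\\\hline
(0,\frac13)&(1,\ -vz,\ v^2z^2)&(p+3c)^2\\
(\frac13,\frac12)&(1,\ -vz^{-1},\ v^2z^{-2})&(3c-p)^2\\
(\frac12,\frac23)&(1-vz)\,(1,\ 0,\ -vz^{-3})&3p(2c-p)
\end{array}
\]
Compare the direct computations in \cite{Li,BB}. For the DAHA of type $A_2$ one
replaces $p$ by $N$.
\end{exa}

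\subsection{Proof of Main Theorem}
\subsubsection{Key Lemmas}
Fix an admissible $c\ne0$ and put $B=B_c$. Let $\mc{G}$ be the group of
automorphisms of $B$ fixing all $e_\lambda$. Let $\varepsilon$ be the Euler grading
and $\beta$ the grading of Proposition \ref{gram}. A grading is \emph{inner} if,
for some $\nu$, it puts $e_\mu Be_\lambda$ in degree $\nu(\mu)-\nu(\lambda)$. Choose
a maximal torus $\mc{T}\subset\mc{G}$ containing $\varepsilon$, $\beta$ and the inner
gradings.

\begin{lem}\label{torus}
Every rational cocharacter of $\mc{T}$ is a linear combination of $\varepsilon$,
$\beta$ and an inner grading.
\end{lem}
\begin{proof}
The group $W$ acts on $\Spec\widehat S$ freely outside codimension two. By purity
of the branch locus, the free locus is the universal cover of the regular locus
of $\Spec\widehat S^W$. So every automorphism of $\widehat S^W$ lifts to an
automorphism of $\widehat S$ normalizing $W$. If the automorphism is bigraded, so
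is the lift, since its commutators with a connected torus lie in $W$. In
particular the lift is linear. By Schur's lemma, the torus of the two gradings
has finite index in the group of all such lifts.

After subtracting a combination of $\varepsilon$ and $\beta$ and clearing
denominators, we may therefore assume that the given grading is integral and
trivial on the centre. Over the Azumaya locus it is a cocharacter of a form of
$PGL$. So over this connected open set there are unique orthogonal idempotents
$u_0\ne0,u_1,u_2,\dots$ with sum $1$ such that $u_iBu_j$ has degree $i-j$. Indeed
they exist \'etale locally, and they descend by uniqueness. The $u_i$ lie in $B$,
because $B$ is reflexive and is Azumaya outside codimension two. They commute
with the primitive idempotents $e_\lambda$, which have degree $0$. So each $u_i$
is a sum of some of the $e_\lambda$, and the grading is inner.
\end{proof}

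\begin{lem}\label{pos}
There are a positive grading $\beta'$, differing from $\beta$ by an inner grading,
and an anti-automorphism $\omega$ of $B$ with the following properties. It fixes
the $e_\lambda$, preserves $\beta'$ and negates $\varepsilon$. The duality defined
by $\omega$ sends $\Delta_c(\lambda)$ to $\Delta_c(\lambda)^\vee$ as an
Euler-graded module.
\end{lem}
\begin{proof}
The duality $\vee$ fixes every $L_c(\lambda,j)$. So it is given by an
anti-automorphism $\omega$ which fixes the $e_\lambda$ and negates $\varepsilon$.
The tori $\mc{T}$ and $\omega\mc{T}\omega^{-1}$ are maximal in the centralizer of
$\varepsilon$. After composing $\omega$ with an element of this centralizer, we
may assume that it normalizes $\mc{T}$. By Lemma \ref{std}(1) this does not change
its effect on standard modules.

Now $\omega$ acts on the cocharacters of $\mc{T}$, and it negates $\varepsilon$ and
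all inner gradings. On the centre, the non-negative gradings form the cone
spanned by $\beta+\varepsilon$ and $\beta-\varepsilon$. The map $\omega$ preserves
this cone and negates $\varepsilon$, so it fixes $\beta$ there. Hence
$\omega\beta-\beta$ is inner, and $\beta'=\frac12(\beta+\omega\beta)$ is fixed by
$\omega$.

By Theorem \ref{wt}, $B$ has a positive grading $\eta$. After conjugation we may
assume first that the $e_\lambda$ have degree $0$, and then that $\eta$ lies in
$\mc{T}$. The grading $\eta+\omega\eta$ is again positive. By Lemma \ref{torus} it
is a multiple of $\beta'$. The multiple is positive, as one sees on the centre.
\end{proof}

\subsubsection{Proof of Main Theorem}
Bigrade $B$ by $(\varepsilon,\beta')$, with the head of each $\Delta_c(\lambda)$ in
degree $(0,0)$. Define $D$ by
\[
[\Delta_c(\lambda)]=\sum_\mu D_{\mu\lambda}(v,z)\,[L_c(\mu)].
\]
This matrix is unipotent for the slope $c/p$ and has non-negative coefficients.
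By Lemma \ref{pos}, $D-1$ contains only positive powers of $v$. The duality
preserves the Euler degree of a module and negates its second degree, so
$[\Delta_c(\lambda)^\vee]=\sum_\mu\overline D_{\mu\lambda}[L_c(\mu)]$. Thus
\[
[\Delta_c(\lambda)]=\sum_\mu(\overline D^{\,-1}D)_{\mu\lambda}\,[\Delta_c(\mu)^\vee].
\]
By Lemma \ref{std}(2), $\langle\Delta_c(\mu),-\rangle$ is a linear function of the
graded multiplicities. By Lemma \ref{std}(3),
$\langle\Delta_c(\mu),\Delta_c(\lambda)^\vee\rangle=\delta_{\mu\lambda}$. Hence
\[
\langle\Delta_c(\mu),\Delta_c(\lambda)\rangle=(\overline D^{\,-1}D)_{\mu\lambda}.
\]
Since $\beta'-\beta$ is inner, Proposition \ref{gram} shows that the left side is
the matrix $v^{-\nu}G^{c/p}v^\nu$ for some $\nu$. So $D=D^{c/p}$ by Lemma
\ref{uniq}, which proves (1). Every interval $I$ contains some admissible $c/p$,
so $D^s$ always exists.

We turn to (2). The module $L_c(\lambda)$ is finite-dimensional, so its Koszul
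complex in $x$ expresses its class as a finite combination of standard classes.
The coefficients are the $m_{\mu\lambda,j}$. Its Hilbert series in a variable $u$
is therefore $(1-u)^{-n}\sum m_{\mu\lambda,j}\,\mu(1)\,u^{d_c(\mu,j)}$. Letting
$u\to1$, we get $\dim L_c(\lambda)=p^nF_\lambda(c/p)$, where on each interval $I$
\[
F_\lambda(s)=\frac{(-1)^n}{n!}\sum_{\mu,j}m_{\mu\lambda,j}\,\mu(1)\,(s\kappa_\mu+j)^n .
\]
Also $\Delta_c(\triv)$ is free over $\F[x^p]^W$, so
$[\overline\Delta_c]=\prod_i(1-z^{d_i})\,[\Delta_c(\triv)]$.

Now fix $N$ and $c$ as in (2), with $s=c/N\in I$. For all $p$ large in terms of
$N$, reduction modulo $p$ gives a bijection between the simple modules in the
principal blocks of $\mc{H}_{N,c}(\bb{C})$ and $\mc{H}_{N,c}(\F)$. It preserves the
numbers $\dim Y(\rho)$ and the multiplicities in $\mathsf{P}$. Choose admissible
integers $c_p$ with $c_p/p\to s$. By Corollary \ref{sum} the simple modules
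correspond to the $L_{c_p}(\lambda)$, and $\mathsf{P}$ corresponds to
$\overline\Delta_{c_p}$. Pass to a sequence of primes on which the resulting
labelling $\mc{L}_\lambda$ is constant. The first formula of (2) now follows from
(1). By \eqref{vol} and Proposition \ref{degrat},
\[
F_\lambda(c_p/p)=\sum_\rho\vol_{c_p/p}(\rho)\dim\mc{L}_\lambda(\rho).
\]
The volumes are continuous in the slope. Letting $p\to\infty$ and using
\eqref{vol} again, we obtain $\dim\mc{L}_\lambda=N^nF_\lambda(s)$. This is the
second formula. \qed

\subsubsection{Two Remarks}
\begin{rem}[Prior results and sources of the ideas]
For modular Lie algebras the analogous theorem is Lusztig's conjecture, proved by
Bezrukavnikov and Mirkovi\'c \cite{BM}. The plan of combining a bar involution
with a positive grading is taken from there and from Kaledin \cite{Ka}. For
$\mf{S}_n$ the rational DAHA in characteristic $p$ was related to the Hilbert
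scheme in \cite{BFG}. Webster \cite{We} describes the corresponding tilting
bundles for quiver gauge theories, which cover the wreath products, by
cylindrical quiver Hecke algebras. For symplectic resolutions, Hikita \cite{Hi}
conjectures a Kazhdan--Lusztig type algorithm based on the stable bases of
Maulik and Okounkov; see also \cite{GN}. Our matrix $U$ plays the role of their
change of stable basis with the slope. Reduction of wall-crossing functors modulo
$p$ is used by Losev \cite{Lo2}.

Proposition \ref{alc} applies Lusztig's completion method \cite{Lus}, in the
manner of \cite{We,Liu}. Weight decompositions on completed fundamental groups
were studied by Pridham \cite{Pr}. The new points here are the use of weights for
the DAHA at a root of unity, their transfer to characteristic $p$, and the
resulting formula. We know of no earlier general formula in types $D$, $E$, $F$
or $G$.
\end{rem}

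\begin{rem}[What is not proved]
The constant $p_0(W)$ is not effective, and we have not made the finite set
$\mc{E}$ explicit. Part (1) omits the at most $|\mc{E}|$ residues which are not
admissible. We expect the formula to hold for them too, but the hypotheses of (L)
prevent us from proving it. Part (2) is not affected by this. We have not treated
unequal parameters, other central characters, or reflection groups which are not
Weyl groups. For the last of these the space $\mc{U}$ of Theorem \ref{lek} is
missing.
\end{rem}

\end{document}
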